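\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[all]{xy}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{criterion}[theorem]{Criterion}
\theoremstyle{definition}
\newtheorem{df}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\X}{\mathbf{X}}
\newcommand{\Diff}{\mathrm{Diff}}
\newcommand{\Emb}{\mathrm{Emb}}
\newcommand{\Sect}{\mathrm{Sect}}
\newcommand{\Mod}{\mathrm{Mod}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
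\newcommand{\hofib}{\mathrm{hofib}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\hq}{/\!\!/}

\title{Flat bundles with volume-preserving $C^1$ holonomy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that every smooth bundle of compact connected manifolds of dimension at least $2$, with non-empty and trivialised boundary, is bordant to a flat bundle whose holonomy consists of volume-preserving $C^1$ diffeomorphisms. In particular, the Miller--Morita--Mumford classes are stably algebraically independent on the discrete group of $C^1$ symplectomorphisms of a surface. We also show that every oriented vector bundle of rank at least $2$ is the normal bundle of a volume-preserving $C^1$ Haefliger structure.

These are volume-preserving counterparts of Tsuboi's theorem on foliations of class $C^1$.
\end{abstract}
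\maketitle

\section{Introduction}

Let $M$ be a compact connected smooth manifold of dimension $n\geq 2$, and let $\mu$ be a \emph{volume} on $M$, by which we always mean a smooth positive density. We write $\Diff_\partial(M)$ for the topological group of smooth diffeomorphisms which are the identity near $\partial M$, and $\Diff^1_\partial(M)$ for its $C^1$ analogue, which has the same weak homotopy type. Let $\Diff^1_\partial(M,\mu)^\delta$ be the subgroup of the latter which preserves $\mu$, with the discrete topology. Its classifying space carries the universal flat $M$-bundle with volume-preserving $C^1$ holonomy, and forgetting the flat structure gives a map
\[
\eta\colon B\Diff^1_\partial(M,\mu)^\delta\longrightarrow B\Diff^1_\partial(M)\simeq B\Diff_\partial(M).
\]
We ask which characteristic classes of $M$-bundles survive pullback along $\eta$.

In the absence of a volume, this depends on the regularity. For $C^2$ holonomy many classes are killed by Bott's vanishing theorem \cite{Bott}. Thurston \cite{Thurston} showed that none is lost for homeomorphisms, and Tsuboi \cite{Tsuboi} proved the same for $C^1$ diffeomorphisms. Both results amount to the contractibility of a Haefliger space, and the volume-preserving version of that space is not contractible, since it carries the transverse volume class. We prove that nevertheless nothing is lost.

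\begin{theorem}\label{thm:main}
If $\partial M\neq\emptyset$, then $\eta$ is surjective on homology with any local coefficients on $B\Diff_\partial(M)$, and in any generalised homology theory. This remains true for the subgroup of those diffeomorphisms which are smooth outside a countable closed set.
\end{theorem}

Thus $\eta^*$ is injective on cohomology with field coefficients, in all degrees. Taking oriented bordism as the homology theory, we see that every smooth $M$-bundle with trivialised boundary over a closed oriented manifold is bordant to a flat bundle with volume-preserving $C^1$ holonomy.

\begin{remark}
The hypothesis on the boundary cannot be dropped. A flat oriented sphere bundle with an invariant volume has vanishing real Euler class \cite{HT}, so the Hopf bundle $S^7\to S^4$ is not bordant to one. Nor is $\eta$ injective on homology in general: for $M=D^2$ its target is contractible, while the Calabi homomorphism is a non-zero class on its source. We do not determine the kernel.
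\end{remark}

\subsection{Surface bundles}

Let $\Sigma_{g,b}$ be a compact connected oriented surface of genus $g$ with $b$ boundary components, let $\omega$ be an area form on it, and let $\Mod_{g,b}$ be its mapping class group. Morita \cite{Morita} showed that the Miller--Morita--Mumford classes $\kappa_i$ with $i\geq 3$ vanish rationally on flat bundles of class $C^2$, so Theorem \ref{thm:main} fails in that class. Kotschick and Morita \cite{KM05} proved that the powers of $\kappa_1$ are stably non-zero on flat bundles with smooth area-preserving holonomy, and asked about $\kappa_2$. Such bundles are studied further in \cite{KM07} and \cite{Nariman}. To our knowledge, no $\kappa_i$ with $i\geq 2$ has been shown to be rationally non-zero for area-preserving holonomy of any regularity. In class $C^1$ we obtain the complete answer.

\begin{corollary}\label{cor:surfaces}
The map
\[
H^i(\Mod_{g,b};\Q)\longrightarrow H^i(\Diff^1_\partial(\Sigma_{g,b},\omega)^\delta;\Q)
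\]
is injective for all $i$ if $b\geq 1$, and for $i\leq\frac23 g$ if $b=0$. In both cases the polynomial ring $\Q[\kappa_1,\kappa_2,\ldots]$ injects into the right-hand side in degrees at most $\frac13(2g-2)$.
\end{corollary}

Here the diffeomorphisms preserve the form $\omega$, and hence the orientation. Our methods do not decide the question about $\kappa_2$ for smooth holonomy.

\subsection{Haefliger structures}

Let $\Gamma_n^{1,\mathrm{vol}}$ be the \'etale groupoid of germs of $C^1$ local diffeomorphisms of $\R^n$ with Jacobian $1$. Its classifying space classifies $C^1$ Haefliger structures with a transverse invariant volume form \cite{Haefliger}. The local version of Theorem \ref{thm:main} says that these satisfy no vanishing theorem of Bott's type for their normal bundles.

\begin{theorem}\label{thm:haefliger}
For $n\geq 2$, the map $B\Gamma_n^{1,\mathrm{vol}}\to B\SL_n(\R)$ which classifies the normal bundle has a right homotopy inverse.
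\end{theorem}

Theorems \ref{thm:main} and \ref{thm:haefliger} are deduced from two technical results, which we describe next.

\subsection{The scanning map}

To an $n$-manifold $U$ we associate in Section \ref{sec:families} a space $\F(U)$ of \emph{flat families}. Its points are the volumes on $U$. A family of points parametrised by a manifold $P$ comes with a foliation of $P\times U$, transverse to the fibres, whose holonomy preserves the volumes, is $C^1$, and is smooth outside a countable set in each fibre. We put $Y=\F(\R^n)$. The group $\GL_n(\R)$ acts on $Y$, so there is a bundle with fibre $Y$ associated to $TU$, and we write $\Sect(U)$ for its space of sections. Once a volume on $U$ is fixed we can impose compact supports, and restriction to small balls defines a \emph{scanning map} $\F_c(U)\to\Sect_c(U)$.

A \emph{tail} in a manifold with a volume is a closed submanifold identified with the half-space $\R^{n-1}\times[-1,\infty)$, on which the volume is the Lebesgue volume $\lambda$.

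\begin{theorem}\label{thm:scanning}
Let $W$ be a connected $n$-manifold without boundary, equipped with a volume and a tail. Then the scanning map $\F_c(W)\to\Sect_c(W)$ is a homology equivalence.
\end{theorem}

\subsubsection{Remarks on the proof of Theorem \ref{thm:scanning}}

This is a theorem of Mather--Thurston type; for smooth volume-preserving diffeomorphisms such a theorem is due to McDuff \cite{McDuff}. As in Segal \cite{Segal} and Kupers \cite{Kupers}, we combine an $h$-principle on open manifolds with the group completion theorem. Kupers' general theorem does not apply directly, because a collar of positive volume has no inverse. Instead we resolve by cuts across a tail, the technique which Cantero and Randal-Williams use for spaces of embedded surfaces \cite[Section 9]{CRW}. Our singular sets are countable so that the cuts can avoid them. As a result we only ever need Moser's theorem for smooth volumes.

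\subsection{Rescaling the volume}

Let $\theta\colon Y\to Y$ multiply all volumes by $2^{-n}$. It commutes with the action of $\GL_n(\R)$.

\begin{theorem}\label{thm:rescaling}
The space $Y$ is $(n-1)$-connected, and $1-\theta_*$ is an automorphism of $\pi_i(Y)$ for every $i\geq n$.
\end{theorem}

It follows that the space of homotopy fixed points of $\theta$ is contractible. This is our substitute for the contractibility of the Haefliger space. It provides an invariant section over every $n$-manifold, although we do not know the homotopy groups of $Y$.

\subsubsection{Remarks on the proof of Theorem \ref{thm:rescaling}}

The inverse of $1-\theta_*$ is a geometric series. We sum it by placing shrinking copies of a cycle along a sequence converging to a point, as Mather \cite{Mather} and Fathi \cite{Fathi} do for homeomorphisms. For the result to be $C^1$, the copies must become $C^1$-close to the identity while being parametrised by one fixed complex. The idea of achieving this by subdividing simplices and placing the pieces side by side is Tsuboi's \cite{Tsuboi}. We need it in a form which involves neither acyclicity nor contractions, and this is Proposition \ref{prop:uniform}. Its proof uses a telescoping trick related to those of Carlsson \cite{Carlsson} and Burago--Ivanov--Polterovich \cite{BIP}.

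\section{Spaces of flat families}\label{sec:families}

In this section we define $\F(U)$ and verify the $h$-principle for it on open manifolds. Throughout, $n\geq 2$, manifolds are second countable, and $B(v,r)\subset\R^n$ is the closed ball of centre $v$ and radius $r$.

\subsection{Presheaves and resolutions}

Following \cite{MW} and \cite{Kupers}, we describe a space by a presheaf of sets $\mathcal{S}$ on the category of smooth manifolds, and call the elements of $\mathcal{S}(P)$ \emph{families over $P$}. The space in question is the realisation of the simplicial set $k\mapsto\mathcal{S}(\Delta^k_e)$, where $\Delta^k_e=\{s\in\R^{k+1}\mid\sum s_i=1\}$, and we denote it by $\mathcal{S}$ too.

This construction extends to presheaves of spaces, where it preserves homotopy colimits and factors through sheafification. Moreover, equivalences of sheaves of spaces are detected on the stalks at the points $0\in\R^m$. For these facts see \cite{ADH}. We impose all support conditions uniformly in the parameter; imposing them locally would change no stalks, and so no homotopy types. The same facts give the first of two criteria.

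\begin{criterion}\label{crit:stalks}
Let $\cR_\bullet\to\mathcal{S}$ be an augmented semi-simplicial presheaf. Suppose that, for every $m$ and every germ $\phi$ of $\mathcal{S}$ at $0\in\R^m$, the semi-simplicial set of germs of $\cR_\bullet$ lying over $\phi$ is contractible. Then $|\cR_\bullet|\to\mathcal{S}$ is a weak equivalence.
\end{criterion}

\begin{criterion}[{\cite[Proposition 4]{MS}, \cite[Section 6]{ERW}}]\label{crit:completion}
Let $f_\bullet\colon E_\bullet\to B_\bullet$ be a map of semi-simplicial spaces such that, for all $p\geq 1$, $b\in B_p$ and $i$, the face map $\hofib_b(f_p)\to\hofib_{d_ib}(f_{p-1})$ is a homology equivalence. Then $\hofib_b(f_0)\to\hofib_b|f_\bullet|$ is a homology equivalence for every $b\in B_0$.
\end{criterion}

\subsection{Tame maps and flat families}

\begin{df}
Let $U$ and $V$ be $n$-manifolds without boundary, and let $O\subset P\times U$ be open. A continuous map $f\colon O\to V$, written $(p,x)\mapsto f_p(x)$, is \emph{tame} if
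\begin{enumerate}[(i)]
\item each $f_p$ is a $C^1$ local diffeomorphism, and $Df_p(x)$ is continuous in $(p,x)$;
\item $f$ is smooth outside a closed subset of $O$ which meets each fibre $\{p\}\times U$ in a countable set.
\end{enumerate}
The smallest such subset is the \emph{singular set} of $f$.
\end{df}

Tameness is a local property. It is preserved by smooth changes of parameter, by fibrewise composition and by fibrewise local inversion.

\begin{df}
A \emph{flat family} on $U$ over $P$ consists of a smooth family $(\rho_p)_{p\in P}$ of volumes on $U$ and a maximal collection of tame maps $f\colon O\to\R^n$, called \emph{charts}, whose domains cover $P\times U$, such that
\begin{enumerate}[(i)]
\item $f_p^*\lambda=\rho_p$ for every chart;
\item any two charts differ locally by a local diffeomorphism of $\R^n$ which does not depend on $p$.
\end{enumerate}
We write $\F(U)(P)$ for the set of flat families.
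\end{df}

This is a sheaf in both $U$ and $P$. A family over a point is just a volume $\nu$, and we also write $\nu$ for the \emph{constant} family over $P$ pulled back from it. The \emph{holonomy} of a flat family from $p$ to a nearby $q$ is given locally by $f_q^{-1}f_p$. It does not depend on the chart, it is tame as a family over $(p,q)$, and it carries $\rho_p$ to $\rho_q$.

If $\phi\in\F(U)(P)$ and $e\colon P\times U'\to U$ is a tame map for which $e_p^*\rho_p$ is a smooth family of volumes, then composing the charts with $e$ defines $e^*\phi\in\F(U')(P)$. In particular, smooth families of embeddings act on $\F$. For $t>0$ we let $\theta_t$ be the automorphism of $\F$ which replaces $\rho$ by $t\rho$ and each chart $f$ by $t^{1/n}f$. It commutes with pullback, and $\theta=\theta_{2^{-n}}$.

\begin{lemma}\label{lem:micro}
The sheaf $\F$ is microflexible. That is, let $K\subset L$ be compact subsets of $U$, let $\phi^0$ be a flat family near $L$ over a simplex $\Delta$, and let $\phi$ be a flat family near $K$ over $\Delta\times[0,1]$ which agrees with $\phi^0$ over $\Delta\times\{0\}$. Then for some $\epsilon>0$ there is a flat family near $L$ over $\Delta\times[0,\epsilon]$ which agrees with both.
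\end{lemma}

\begin{proof}
On some neighbourhood $V$ of $K$, and for small $t$, the holonomy of $\phi$ from $(p,t)$ to $(p,0)$ is a tame family $e_{p,t}$ with $e_{p,0}=\Id$ and $\phi=e^*\phi^0$. Let $S\subset\Delta\times V$ be the part of its singular set where $t=0$.

We claim that there is a compactly supported smooth function $\chi\colon\Delta\times V\to[0,1]$, equal to $1$ near $\Delta\times K$, such that the support $C$ of its derivative along $V$ is disjoint from $S$. Fix a cut-off function $\chi_0$ for $K$ in $V$. For each $p$, the values of $\chi_0$ on the fibre $S_p$, together with $0$ and $1$, form a countable compact set. Some closed interval in $(0,1)$ misses this set, and we compose $\chi_0$ with a function which rises from $0$ to $1$ inside that interval. The result has the required properties for parameters near $p$, and a partition of unity on $\Delta$ gives $\chi$.

Put $\tilde e_{p,t}(x)=e_{p,t\chi(p,x)}(x)$, extended by the identity. For small $t$ the map $e$ is smooth near $C$, so there $\tilde e$ is a smooth family of local diffeomorphisms. Away from $C$ the function $\chi$ depends locally on $p$ alone. There $\tilde e$ is locally the identity or a reparametrisation of $e$, so it is tame and pulls the volumes back to a smooth family. Hence $\tilde e^*\phi^0$ is defined, and it is the required family.
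\end{proof}

\subsection{Scanning on open manifolds}

As a model for the space of sections we use the space of equivariant maps
\[
\Sect(U)=\mathrm{map}^{\GL_n}\big(E\GL_n\times\Emb(\R^n,U),\,Y\big),
\]
recalling that $\Emb(\R^n,U)$ is naturally equivalent to the frame bundle of $U$. The scanning map $j\colon\F(U)\to\Sect(U)$ is adjoint to pullback. It is natural for families of embeddings and for the maps $\theta_t$.

Given a volume $\mu$ on $U$ and a closed set $V\subset U$, a flat family is \emph{supported in $V$} if it equals the constant family $\mu$ on $U\setminus V$. The space of sections supported in $V$ is the homotopy fibre of $\Sect(U)\to\Sect(U\setminus V)$ over $j(\mu)$. Taking colimits over compact $V$ defines $\F_c(U)=\F_c(U;\mu)$ and $\Sect_c(U)$. By Lemma \ref{lem:micro} we may apply Gromov's $h$-principle for microflexible invariant sheaves, which reads as follows.

\begin{theorem}[{\cite{Gromov}, \cite[Theorem 1.1]{Kupers}}]\label{thm:gromov}
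Let $V$ be an $n$-manifold with no compact components, and let $\mu$ be a volume defined near its boundary. Then scanning is a weak equivalence from the space of flat families on $V$ equal to $\mu$ near $\partial V$ to the space of sections over $V$ equal to $j(\mu)$ near $\partial V$.
\end{theorem}

\begin{lemma}\label{lem:connected}
The space $Y$ is $(n-1)$-connected.
\end{lemma}

\begin{proof}
Let $i<n$. By Theorem \ref{thm:gromov}, an element of $\pi_i(Y)$ is represented by a volume $u\lambda$ on $D^i\times\R^{n-i}$ with $u=1$ near the boundary. The maps
\[
e_t(x)=\Big(x_1,\ldots,x_{n-1},\ (1-t)x_n+t\int_0^{x_n}u(x_1,\ldots,x_{n-1},y)\,dy\Big)
\]
are embeddings, and are the identity near the boundary. So $e^*\lambda$ is a path from $\lambda$ to $u\lambda$.
\end{proof}

\subsection{Compactly supported families}

Let $G(U,\nu)$ be the discrete group of compactly supported tame diffeomorphisms of $U$ which preserve the volume $\nu$. We put $G=G(\R^n,\lambda)$, and write $\G$ for the presheaf of groups of compactly supported tame families of elements of $G$.

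\begin{lemma}\label{lem:compact}
Let $U$ be connected and let $\nu$ be a point of $\F_c(U;\mu)$.
\begin{enumerate}[(i)]
\item The \emph{excess} $\int(\nu-\mu)$ defines an injection $\pi_0\F_c(U;\mu)\to\R$.
\item For each simplex $\phi$ in the component of $\nu$ there is a compactly supported tame family of diffeomorphisms $h$ with $h^*\phi=\nu$. It is unique up to right multiplication by $G(U,\nu)$.
\item The map $\G/G\to\F_c(\R^n;\lambda)$ sending $h$ to $(h^{-1})^*\lambda$ is a weak equivalence onto the component of $\lambda$.
\end{enumerate}
\end{lemma}

\begin{proof}
As the supports are compact, holonomy is defined on all of $U$ along any path of parameters, and depends only on its homotopy class. Hence the excess is constant along paths. By Moser's theorem \cite{Moser}, two volumes with the same excess differ by a compactly supported smooth isotopy. This proves (i), and composing such a diffeomorphism with the holonomy from a vertex gives the family $h$ of (ii). Two such families differ by one which preserves the constant family $\nu$, and so is independent of the parameter.

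By (ii), $\G/G$ consists of the simplices with $\rho_p=\lambda$ for all $p$. Moser's construction assigns to each volume $\rho$ of excess zero, supported in a given open cube, a diffeomorphism $m(\rho)$ supported in that cube with $m(\rho)^*\rho=\lambda$. It depends smoothly on $\rho$, and $m(\lambda)=\Id$. Pulling back along $m((1-t)\lambda+t\rho_p)$ retracts the families of excess zero supported in the cube onto those with $\rho_p=\lambda$. Letting the cube grow gives (iii).
\end{proof}

\section{Resolutions by cuts}\label{sec:cuts}

In this section we prove Theorem \ref{thm:scanning}. Let $\mu$ be the volume of $W$. Using the coordinates of the tail, we put
\[
T=\R^{n-1}\times(0,\infty),\qquad N_a=\R^{n-1}\times\{a\},\qquad W_a=W\setminus(\R^{n-1}\times[a,\infty)),
\]
and $W_\infty=W$. A \emph{tube} is a set $D_R\times[0,\infty)$, where $D_R\subset\R^{n-1}$ is the closed disc of radius $R$. For $U=W$ or $U=T$, let $\F_+(U)$ and $\Sect_+(U)$ be the spaces of flat families and of sections which are supported in the union of a compact set and a tube.

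\subsection{Extension by a volume}

\begin{lemma}\label{lem:extension}
Let $\mu'$ be a point of $\F_+(W)$ and let $0\leq a<b\leq\infty$. Then the inclusion $\F_c(W_a;\mu')\to\F_c(W_b;\mu')$ is a homology equivalence.
\end{lemma}

\begin{proof}
Given compact sets $K\subset W_a$ and $K'\subset W_b$, we will find a smooth diffeomorphism $g$ of $W_b$, isotopic to the identity with compact support, which preserves $\mu'$, is the identity near $K$, and satisfies $g(K')\subset W_a$. Pushing forward by $g$ is then homotopic to the identity of $\F_c(W_b;\mu')$, fixes the chains supported in $K$, and carries the chains supported in $K'$ into $\F_c(W_a;\mu')$. This gives both surjectivity and injectivity.

Choose $-1<a'<a$ with $K\subset W_{a'}$, and let $S=\R^{n-1}\times(a',b)$. Let $V\subset S$ be a set $D_R\times(a',b']$ with $b'<b$, with its corners rounded, which contains $K'\cap S$. The volume of $V$ is finite and that of $S\cap W_a$ is infinite. So by first compressing the last coordinate and then stretching the others, we obtain a compactly supported isotopy of $S$ ending at a diffeomorphism $h$ with $h(V)\subset W_a$ and $\mu'(h(V))=\mu'(V)$.

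The compactly supported form $h^*\mu'-\mu'$ has integral zero over each of the two components of $S\setminus\partial V$. It therefore has a compactly supported primitive which pulls back to zero on $\partial V$. Moser's isotopy for this primitive preserves $V$, and ends at a diffeomorphism $h'$ with $(hh')^*\mu'=\mu'$. We take $g=hh'$.
\end{proof}

\subsection{The resolution}

Let $\D$ be the presheaf of smooth families of compactly supported diffeomorphisms of $T$. For a tuple $a=(a_0<\cdots<a_p)$ of positive numbers, let $N_a=\bigcup_iN_{a_i}$, and let $\D_a\subset\D$ consist of the families which are the identity near $N_a$. If $\nu$ is a germ along $N_a$ of a volume which equals $\lambda$ outside a tube, let $\F_+(U;\nu)\subset\F_+(U)$ consist of the families which equal the constant family $\nu$ near $N_a$.

\begin{df}
For $U=W$ or $U=T$, let $\cR_\bullet(U)$ be the semi-simplicial presheaf
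\[
\cR_p(U)=\coprod_{a,\,\nu}\D\times_{\D_a}\F_+(U;\nu),
\]
whose $i$th face map forgets $a_i$. It is augmented over $\F_+(U)$ by $(h,\phi)\mapsto(h^{-1})^*\phi$.
\end{df}

\begin{lemma}\label{lem:resolution}
The map $|\cR_\bullet(U)|\to\F_+(U)$ is a weak equivalence.
\end{lemma}

\begin{proof}
We use Criterion \ref{crit:stalks}. A $p$-simplex over a germ $\phi$ is a pair $(a,h\D_a)$ such that $h^*\phi$ is constant near $N_a$, and the coset $h\D_a$ is determined by the restriction of $h$ to a neighbourhood of $N_a$. Suppose given finitely many simplices, possibly none, and choose representatives $h$ for them.

Cover $\{0\}\times U$ by countably many charts of $\phi$. Their singular sets meet this fibre in a countable set, so we may choose $b$ such that $N_b$ misses that set, and such that $b-1$ is positive and lies above all the given levels and the supports of all the given $h$. Near $N_b$, the holonomy of $\phi$ from $0$ to nearby parameters is then a smooth family of embeddings. It is the identity at the parameter $0$ and outside a tube. Hence it agrees near $N_b$ with a germ $h_b$ of $\D$ supported above $N_{b-1}$, and $h_b^*\phi$ is constant near $N_b$.

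The simplices $((a,b),hh_b)$ form a cone with apex $(b,h_b)$ on the given ones. Thus the semi-simplicial set over $\phi$ is non-empty and each of its finite subcomplexes is null-homotopic in it.
\end{proof}

\begin{lemma}\label{lem:fibres}
The restriction map $\cR_\bullet(W)\to\cR_\bullet(T)$ satisfies the hypothesis of Criterion \ref{crit:completion}. Its homotopy fibre over the $0$-simplex $(\Id,\lambda)$ with $a_0=1$ is $\F_c(W_1)$.
\end{lemma}

\begin{proof}
Since $\D_a$ acts freely on $\D$, the homotopy fibre over a point $(h,\psi)$ is that of $\F_+(W;\nu)\to\F_+(T;\nu)$ over the volume $\psi$, compatibly with the face maps. Cutting along $N_{a_0}$ gives decompositions
\[
\F_+(W;\nu)=\mathcal{L}(W)\times\mathcal{U},\qquad \F_+(T;\nu)=\mathcal{L}(T)\times\mathcal{U}
\]
into the families below and above the cut. By Theorem \ref{thm:gromov}, $\mathcal{L}(T)$ is a colimit of spaces of sections over $D_R\times(0,a_0]$ relative to its boundary. This manifold deformation retracts to its boundary, so $\mathcal{L}(T)$ is weakly contractible. We may therefore replace the target by $\mathcal{U}$, again compatibly with the face maps, and the homotopy fibre is $\mathcal{L}(W)$.

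Choose a point $\mu'$ of $\F_+(W)$ which agrees with $\psi$ near and above $N_{a_0}$. Then $\mathcal{L}(W)=\F_c(W_{a_0};\mu')$. The faces $d_i$ with $i>0$ induce the identity of this space, and $d_0$ induces its inclusion into $\F_c(W_{a_1};\mu')$. This is a homology equivalence by Lemma \ref{lem:extension}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:scanning}}

Scanning gives a commutative diagram
\[
\xymatrix{
\F_c(W)\ar[d] & \F_c(W_0)\ar[l]\ar[r]\ar[d] & \F_+(W)\ar[r]\ar[d]^{\simeq} & \F_+(T)\ar[d]^{\simeq}\\
\Sect_c(W) & \Sect_c(W_0)\ar[l]\ar[r] & \Sect_+(W)\ar[r] & \Sect_+(T).
}
\]
The supports allowed in the last two columns are exhausted by connected non-compact submanifolds, so the marked maps are weak equivalences by Theorem \ref{thm:gromov}. The last three terms of the bottom row form a homotopy fibre sequence. By Lemmas \ref{lem:resolution} and \ref{lem:fibres} and Criterion \ref{crit:completion}, together with Lemma \ref{lem:extension} for $W_0\subset W_1$, the map from $\F_c(W_0)$ to the homotopy fibre of $\F_+(W)\to\F_+(T)$ is a homology equivalence. Hence so is the second vertical map.

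The upper left-hand map is a homology equivalence by Lemma \ref{lem:extension}. The lower one is the inclusion of the fibre of restriction to $\R^{n-1}\times[0,\infty)$. The space of compactly supported sections over a closed half-space is contractible, so this map is a weak equivalence, and the theorem follows. \qed

\section{Uniform subdivision}\label{sec:subdivision}

Barycentric subdivision makes a cycle of $\G/G$ as $C^1$-small as we like, at the cost of increasing the number of its simplices. In this section we show that the cost can be paid by enlarging the supports instead.

\subsection{Small simplices}

From now on it is convenient to use closed simplices. We let $X$ be the simplicial set with
\[
X_k=\G(\Delta^k)/G,
\]
which has a single vertex. This does not change the homotopy type. Indeed, let $\beta$ be a smooth function which vanishes on $(-\infty,0]$ and is positive elsewhere. The maps $\Delta^k_e\to\Delta^k$ given by $s_i\mapsto\beta(s_i)/\sum_l\beta(s_l)$ commute with the inclusions of faces and are linearly homotopic to the identity, so precomposition with them is a homotopy inverse to restriction.

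The \emph{support} of a simplex $f=[h]$ is the closure of the union of the supports of the maps $h_sh_{s'}^{-1}$, and its \emph{norm} is
\[
\|f\|=\sup_{s,s',x}\big|D(h_sh_{s'}^{-1})(x)-I\big|.
\]
Neither increases when $h$ is precomposed with an affine map of simplices. We write $\tau_vf$ for the conjugate of $f$ by the translation by $v$. If $f=[h]$ and $f'=[h']$ have disjoint supports, we normalise $h$ and $h'$ to be the identity at some common point of the simplex and put $f\oplus f'=[hh']$. This is independent of the point and commutes with the simplicial operators, and $\|f\oplus f'\|=\max(\|f\|,\|f'\|)$.

\begin{lemma}\label{lem:subdivision}
For $\epsilon>0$, the inclusion of the subcomplex $X_\epsilon\subset X$ of simplices of norm less than $\epsilon$ is a homology equivalence.
\end{lemma}

\begin{proof}
The barycentric subdivision operator and its chain homotopy to the identity are given by affine maps, so they act on the chains of $X$ and preserve those of $X_\epsilon$. By uniform continuity of $Dh_s(x)$, each chain lies in $X_\epsilon$ after finitely many subdivisions.
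\end{proof}

\begin{df}
For a countable set $J$, let $\X(J)=X^J$. Let $\X^0(J)\subset\X(J)$ be the subcomplex of those simplices $(f_j)$ with $\|f_j\|\to0$, meaning that for each $\epsilon>0$ only finitely many of the norms exceed $\epsilon$.
\end{df}

A map $d\colon J'\to J$ with finite fibres induces a map $d^*\colon\X(J)\to\X(J')$, which preserves these subcomplexes.

\begin{proposition}\label{prop:uniform}
For every countable set $J$, the inclusion $\X^0(J)\to\X(J)$ is a homology equivalence.
\end{proposition}

Let $Q(J)$ be the unnormalised chain complex of the pair $(\X(J),\X^0(J))$. We prove that $H_kQ(J)=0$ by induction on $k$, for all $J$ at once. The case $k=0$ is clear. For the rest of the section we fix $k\geq1$, assume the result in degrees less than $k$, and write $H(J)=H_kQ(J)$.

\subsection{Placing simplices side by side}

Fix $J$. By a \emph{set over $J$} we mean a set $A=\coprod_{j\in J}A_j$ with each $A_j$ finite. A map $d\colon A'\to A$ over $J$ induces a map $d_*\colon\Z^{A'}\to\Z^A$ by summing over its fibres.

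\begin{lemma}\label{lem:pairing}
For each set $A$ over $J$ there is a bi-additive pairing
\[
\langle-,-\rangle\colon\Z^A\times H(A)\longrightarrow H(J).
\]
These satisfy $\langle c,d^*\zeta\rangle=\langle d_*c,\zeta\rangle$ for every map $d$ over $J$, and $\langle1,\zeta\rangle=\zeta$ when $A=J$.
\end{lemma}

\begin{proof}
For a function $R\colon A\to(0,\infty)$, let $\X_R\subset\X(A)$ consist of the simplices with $f_a$ supported in $B(0,R_a)$ for each $a$, and let $\X^0_R=\X_R\cap\X^0(A)$. The directed union of the $\X_R$ is $\X(A)$. By the inductive assumption and the K\"unneth theorem, the two projections identify $H_k(\X(A)^2,\X^0(A)^2)$ with $H(A)\oplus H(A)$. Hence, given $\zeta\in H(A)$, for large enough $R$ we may lift $\zeta$ to a class $\tilde\zeta\in H_k(\X_R,\X_R^0)$ which satisfies
\begin{equation}\label{eq:primitive}
\mathrm{diag}_*\tilde\zeta=(i_1)_*\tilde\zeta+(i_2)_*\tilde\zeta\ \in\ H_k(\X_R\times\X_R,\X^0_R\times\X^0_R),
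\end{equation}
where $i_1$ and $i_2$ are the inclusions of the axes.

A \emph{placement} $\cP$ consists of a finite set $\cP_j\subset A_j\times\R^n$ for each $j$, such that the balls $B(v,R_a)$ with $(a,v)\in\cP_j$ are disjoint. Its \emph{multiplicity} is the function $A\to\N$ which counts how often each label occurs. It defines a map of pairs
\[
\cP\colon(\X_R,\X_R^0)\longrightarrow(\X(J),\X^0(J)),\qquad \cP(f)_j=\bigoplus_{(a,v)\in\cP_j}\tau_vf_a,
\]
and we put $[\cP]=\cP_*\tilde\zeta$. If a placement is the disjoint union of $\cP$ and $\cP'$, then applying the map $(f,f')\mapsto\cP(f)\oplus\cP'(f')$ to \eqref{eq:primitive} gives
\begin{equation}\label{eq:additive}
[\cP\sqcup\cP']=[\cP]+[\cP'].
\end{equation}
We will show that $[\cP]$ depends only on the multiplicity of $\cP$.

Call $\cP$ and $\cP'$ \emph{adjacent} if there are isotopies $g^j\in\G(\Delta^1)$ starting at the identity, with $\|g^j\|\to0$, such that the end of $g^j$ carries the labelled balls of $\cP_j$ to those of $\cP'_j$ and is a translation on each of them. In that case $(s,t)\mapsto g^j_th^j_s$ defines a simplicial homotopy from $\cP$ to $\cP'$. The norms of its simplices are at most $(1+\|g^j\|)^2(1+\|h^j\|)-1$, so it is a homotopy of pairs, and $[\cP]=[\cP']$.

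Any translation agrees on any given compact set with the end of a volume-preserving isotopy of arbitrarily small norm: take a compactly supported divergence-free field which is constant near the origin, and conjugate a short piece of its flow by a large dilation. So translating each $\cP_j$ by an arbitrary vector gives an adjacent placement.

Now let $\cP$ and $\cP'$ have the same multiplicity, and choose positive numbers $\epsilon_j\to0$. Fix $j$ and omit it from the notation. As $n\geq2$, the balls of $\cP$ can be moved to those of $\cP'$ while remaining disjoint, and this motion extends to a smooth volume-preserving isotopy supported in some ball $B(0,r)$. Subdividing time, we obtain placements $\cP=\cP^0,\cP^1,\ldots,\cP^m=\cP'$, each carried to the next by an isotopy of norm less than $\epsilon$ supported in that ball. Let $w$ be a vector of length $3r$, and put
\[
\mathcal{M}=\bigsqcup_{0<t<m}(\cP^t+tw).
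\]
We do this for every $j$. In the list
\[
\cP\sqcup\mathcal{M},\qquad\bigsqcup_{0\leq t<m}(\cP^{t+1}+tw),\qquad\mathcal{M}\sqcup(\cP'+mw),
\]
the first placement is adjacent to the second, by performing all $m$ isotopies at once in disjoint balls. The second is adjacent to the third, by translating by $w$. Using \eqref{eq:additive} to cancel $[\mathcal{M}]$, we find that $[\cP]=[\cP'+mw]=[\cP']$.

For $c\in\N^A$ we define $\langle c,\zeta\rangle=[\cP]$, where $\cP$ has multiplicity $c$. Any two choices of $(R,\tilde\zeta)$ become equal after increasing $R$, so this is well defined and additive in $\zeta$. It is additive in $c$ by \eqref{eq:additive}, and so extends to $\Z^A$. For the first identity we use the radii $R\circ d$ and the lift $d^*\tilde\zeta$, and relabel the balls by $d$. For the second we use a single ball at the origin.
\end{proof}

\subsection{Proof of Proposition \ref{prop:uniform}}

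Let $z$ be a $k$-chain of $\X(J)$ whose boundary lies in $\X^0(J)$. Choose positive numbers $\epsilon_j\to0$ such that $\|u_j\|<\epsilon_j$ for each of the finitely many simplices $u$ occurring in $\partial z$. The $j$th component $z_j$ of $z$ is a cycle modulo $X_{\epsilon_j}$, so by Lemma \ref{lem:subdivision} we may write
\begin{equation}\label{eq:pointwise}
z_j=\partial b_j+c_j,\qquad c_j\in C_k(X_{\epsilon_j}).
\end{equation}
For each $j$ choose a finite set of simplices of $X$, closed under taking faces, which contains the $j$th components of the simplices of $z$ and the simplices of $b_j$ and $c_j$. Let $A^i$ be the set over $J$ formed by their $i$-simplices, and let $E^i\subset A^i$ consist, over $j$, of those of norm less than $\epsilon_j$. The face maps $d_l\colon A^i\to A^{i-1}$ are maps over $J$ and carry $E^i$ to $E^{i-1}$. Put $\delta=\sum_l(-1)^ld_l^*$. It commutes with $\partial$ and satisfies $\delta^2=0$.

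Let $Q^i$ be the kernel of the restriction $Q(A^i)\to Q(E^i)$. The restriction is split, by extending with the base point, so $Q^i$ has no homology in degrees less than $k$. Also $\delta(Q^{i-1})\subset Q^i$. There is a tautological $i$-simplex $t_i$ of $\X(A^i)$. It defines an element of $Q^i$, and $\partial t_i=\delta t_{i-1}$.

Starting with $y_{-1}=0$, we choose $(i+1)$-chains $y_i\in Q^i$ for $0\leq i<k$ with
\[
\partial y_i=t_i-\delta y_{i-1}.
\]
This is possible because the right-hand side has boundary $\delta(t_{i-1}-\partial y_{i-1})=0$. For the same reason $\zeta=t_k-\delta y_{k-1}$ is a $k$-cycle of $Q^k$. We regard $(z_j)$ and $(c_j)$ as elements of $\Z^{A^k}$ and $(b_j)$ as an element of $\Z^{A^{k+1}}$, and we pair \eqref{eq:pointwise} with $[\zeta]$.

Since $\delta\zeta=\delta t_k=\partial t_{k+1}$, we have $\langle(\partial b_j),[\zeta]\rangle=\langle(b_j),[\delta\zeta]\rangle=0$. Since $(c_j)$ comes from $\Z^{E^k}$ and $\zeta$ restricts to zero on $E^k$, we have $\langle(c_j),[\zeta]\rangle=0$. Therefore $\langle(z_j),[\zeta]\rangle=0$.

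On the other hand, write $z=\sum n_ss$ and $\partial z=\sum m_uu$. Each $s$ may be regarded as a section $J\to A^k$, with $s^*t_k=s$, and each $u$ as a section $J\to E^{k-1}$. By Lemma \ref{lem:pairing}, the class $\langle(z_j),[\zeta]\rangle$ is represented by
\[
\sum n_ss^*\zeta=z-\sum m_uu^*y_{k-1}=z,
\]
because $y_{k-1}$ restricts to zero on $E^{k-1}$. So $[z]=0$, which completes the induction. \qed

\section{Infinite sums}\label{sec:sums}

In this section we prove Theorem \ref{thm:rescaling}. Let $K\simeq\Omega^n_0Y$ be the component of $j(\lambda)$ in $\Sect_c(\R^n)$. By Theorem \ref{thm:scanning} and Lemma \ref{lem:compact}, scanning gives a homology equivalence
\[
\iota\colon X\longrightarrow K.
\]
As $K$ is a connected double loop space, free and based homotopy classes of maps from a connected space to $K$ agree, and they form an abelian group. If $f$ and $f'$ are maps to $X$ whose values are supported in two disjoint balls, then $\iota(f\oplus f')\simeq\iota f+\iota f'$, since juxtaposition of sections is the loop sum. Also $\iota\tau_v\simeq\iota$.

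\subsection{Linear maps}

For $A\in\GL_n^+(\R)$, the map $\Phi_A=\theta_{\det A}\circ(A^{-1})^*$ of $\F(\R^n)$ fixes $\lambda$. It acts on $\F_c(\R^n)$ and on $\Sect_c(\R^n)$, compatibly with scanning, and on $X$ it is $[h]\mapsto[AhA^{-1}]$. On a section $s\colon\R^n\to Y$ it is $s\mapsto\Phi_A\circ s\circ A^{-1}$. As $\GL_n^+(\R)$ is connected and $Y$ is simply-connected, it follows that $\Phi_A$ acts on $\pi_q\Sect_c(\R^n)=\pi_{n+q}(Y)$ as $\theta_{\det A}$ does. We will use two such maps,
\[
\Phi=\Phi_{\frac12I},\qquad\Psi=\Phi_{\mathrm{diag}(1,\ldots,1,2^{-n})}.
\]
They commute, and both induce $\theta_*$. The first preserves norms. The second changes norms by a bounded factor, but it commutes with translations in the direction of the first basis vector $e_1$.

\subsection{The sum maps}

Write $\X=\X(\N)$ and $\X^0=\X^0(\N)$. For an integer $C\geq20$, let $\X^C\subset\X^0$ consist of the simplices with $f_j$ supported in $B(0,j+C)$ for every $j$, and let $\X^\infty=\bigcup_C\X^C$. We have the evaluation map $\ev(f)=f_0$ and the shift $(Sf)_j=f_{j+1}$, which carries $\X^C$ to $\X^{C+1}$. We let $\Psi$ act on all these spaces componentwise.

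Put $r_j=2^{-j}(j+C)$. Since $r_{j+1}\leq\frac{21}{40}r_j$, the balls $B_j=B(20r_je_1,4r_j)$ are disjoint, and they converge to the origin. Suppose that families $h^j\in\G(\Delta^k)$ are supported in $B_j$, are the identity at the first vertex, and have norms tending to $0$. Then their product lies in $\G(\Delta^k)$. Indeed, on $B_j$ we have $|x|\geq16r_j$ and $|h^j_s(x)-x|\leq4r_j\|h^j\|$. So the product has derivative $I$ at the origin, and its derivative is continuous there, uniformly in $s$. Its singular set lies in the union of those of the $h^j$ and $\Delta^k\times\{0\}$. We may therefore define
\[
\Sigma_C\colon\X^C\longrightarrow X,\qquad\Sigma_C(f)=\bigoplus_{j\geq0}\tau_{20r_je_1}\Phi^jf_j.
\]

\begin{lemma}\label{lem:sums}
As maps $\X^C\to K$, we have
\begin{enumerate}[(i)]
\item $\iota\Sigma_C\simeq\iota\Sigma_{C+1}$;
\item $\iota\Sigma_C\simeq\iota\,\ev+\Phi\,\iota\Sigma_{C+1}S$;
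\item $\iota\Sigma_C\Psi\simeq\Psi\iota\Sigma_C$.
\end{enumerate}
\end{lemma}

\begin{proof}
The $j$th summand of $\Sigma_C$ is supported in $B(20r_je_1,r_j)$, and that of $\Sigma_{C+1}$ is its translate by $\frac{20}{j+C}r_je_1$. Take a smooth divergence-free field which is supported in $B(0,4)$ and equal to $e_1$ on $B(0,2)$. Run its flow for time $\frac{20}{j+C}\leq1$, and transport it to $B_j$ by a dilation and a translation. This isotopy effects the required translation, and its norm tends to $0$ with $j$. The product of these isotopies lies in $\G(\Delta^1)$, and left multiplication by it is a homotopy from $\Sigma_C$ to $\Sigma_{C+1}$. This proves (i).

For (ii), the definition gives $\Sigma_C=\tau_{20r_0e_1}\ev\oplus\Phi\Sigma_{C+1}S$. The two summands are supported in the disjoint balls $B(20r_0e_1,r_0)$ and $B(0,21r_1)$. Finally, $\Psi$ commutes with $\Phi$ and with the translations involved, so $\Sigma_C\Psi=\Psi\Sigma_C$, which gives (iii).
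\end{proof}

\subsection{Spherical classes}

Our comparisons are homological, while Theorem \ref{thm:rescaling} concerns homotopy groups. The Bousfield--Kan tower lets us pass from the former to the latter. We write $K$ also for its singular complex.

\begin{lemma}\label{lem:BK}
For each $q\geq1$ there is a functor $\hat\pi$ from pointed connected simplicial sets to groups, with a natural map $\pi_q\to\hat\pi$, such that
\begin{enumerate}[(i)]
\item $\hat\pi$ preserves filtered colimits and inverts homology equivalences;
\item there is a retraction $r\colon\hat\pi(K)\to\pi_q(K)$ which commutes with all pointed self-maps of $K$;
\item writing $f_\#=r\circ\hat\pi(f)$ for $f\colon Z\to K$, we have $(f+f')_\#=f_\#+f'_\#$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\{\Z_sZ\}$ be the integral Bousfield--Kan tower of $Z$. Each $\Z_s$ is a finite totalisation of iterates of the free abelian group functor, so it preserves filtered colimits and turns homology equivalences into weak equivalences. For a nilpotent space $Z$, the map from the constant tower $\{\pi_qZ\}$ to $\{\pi_q\Z_sZ\}$ is a pro-isomorphism \cite[Chapter III, \S6]{BK}.

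We may thus choose $t\leq s$ such that, for both $Z=K$ and $Z=K\times K$, the map $\pi_qZ\to\pi_q\Z_tZ$ is injective and its image contains that of $\pi_q\Z_sZ$. Put $\hat\pi=\pi_q\Z_s$. For these two spaces we obtain retractions $\hat\pi(Z)\to\pi_q(Z)$, natural for all pointed maps between them. Naturality for the two projections and the sum $K\times K\to K$ gives (iii).
\end{proof}

\begin{lemma}\label{lem:slow}
For each $\xi\in\hat\pi(X)$ there is an element $\tilde\xi\in\hat\pi(\X^\infty)$ with $\ev_*\tilde\xi=\xi$ and $S_*\tilde\xi=\tilde\xi$. If $\Psi_*\xi=\xi$, then we may also arrange that $\Psi_*\tilde\xi=\tilde\xi$.
\end{lemma}

\begin{proof}
By Proposition \ref{prop:uniform} we have $\hat\pi(\X^0)\cong\hat\pi(\X)$. So the image of $\xi$ under the diagonal $X\to\X$ comes from an element $\xi'\in\hat\pi(Z)$, for some finite subcomplex $Z\subset\X^0$.

Let $a,b\colon\N\to\N$ be given by $a(i)=\lfloor i/2\rfloor$ and $b(i)=\lceil i/2\rceil$. The maps $a^*$ and $b^*$ fix the diagonal, so $a^*\xi'=b^*\xi'$ in $\hat\pi(\X^0)$. If $\Psi_*\xi=\xi$, then in the same way $\Psi_*a^*\xi'=a^*\xi'$. These equations already hold in $\hat\pi(Z')$ for some finite subcomplex $Z'\subset\X^0$ containing $a^*Z$, $b^*Z$ and $\Psi a^*Z$.

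As $Z'$ is finite, there are radii $R_i$ such that the $i$th components of its simplices are supported in $B(0,R_i)$. Let $m\colon\N\to\N$ be a non-decreasing surjection, and put $l(j)=m(j)+m(j+1)$. If $m$ grows slowly enough then $R_{l(j)}\leq j+C$ for some $C$ and all $j$, so that $l^*Z'\subset\X^\infty$. We have $al(j)=m(j)$ and $bl(j)=m(j+1)$, and therefore $l^*b^*=Sl^*a^*$. Hence $\tilde\xi=l^*a^*\xi'$ is fixed by $S_*$, and by $\Psi_*$ if $\xi$ is. Finally $\ev\circ l^*a^*=\ev$, which is the identity on the diagonal.
\end{proof}

\subsection{Proof of Theorem \ref{thm:rescaling}}

The connectivity of $Y$ is Lemma \ref{lem:connected}. By Theorem \ref{thm:scanning} and Lemma \ref{lem:compact}, the excess identifies $\pi_n(Y)=\pi_0\F_c(\R^n)$ with $\R$. The excess is additive under juxtaposition and $\Phi$ multiplies it by $2^{-n}$, so $1-\theta_*$ is invertible in degree $n$.

Now let $q\geq1$, so that $\pi_{n+q}(Y)=\pi_q(K)$. By Lemmas \ref{lem:sums} and \ref{lem:BK}, the maps $(\iota\Sigma_C)_\#$ assemble to a map $\sigma\colon\hat\pi(\X^\infty)\to\pi_q(K)$ which satisfies
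\[
\sigma=\iota_\#\ev_*+\theta_*\sigma S_*,\qquad\sigma\Psi_*=\theta_*\sigma.
\]
Given $x\in\pi_q(K)$, let $\xi$ be its image in $\hat\pi(K)\cong\hat\pi(X)$, so that $\iota_\#\xi=x$. Choose $\tilde\xi$ by Lemma \ref{lem:slow} and put $y=\sigma(\tilde\xi)$. The first equation gives
\[
y=x+\theta_*y,
\]
so $1-\theta_*$ is surjective. If $\theta_*x=x$ then $\Psi_*\xi=\xi$, and we may choose $\tilde\xi$ to be fixed by $\Psi_*$. The second equation then gives $y=\theta_*y$, and so $x=0$. Thus $1-\theta_*$ is injective. \qed

\section{Invariant sections and flat bundles}

In this section we deduce the results on characteristic classes stated in the introduction.

\begin{proposition}\label{prop:fixed}
There is a $\GL_n$-equivariant map $s\colon E\GL_n\to Y$.
\end{proposition}

\begin{proof}
Let $Y^\theta$ be the space of paths $\gamma$ in $Y$ with $\gamma(1)=\theta\gamma(0)$. Evaluation at $0$ is a fibration $Y^\theta\to Y$ with fibre $\Omega Y$, whose connecting homomorphism is $1-\theta_*$ up to sign. By Theorem \ref{thm:rescaling}, $Y^\theta$ is weakly contractible. As $\theta$ commutes with $\GL_n$, this group acts on $Y^\theta$ and the fibration is equivariant. Being weakly contractible, $Y^\theta$ receives an equivariant map from $E\GL_n$.
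\end{proof}

\subsection{Proof of Theorem \ref{thm:haefliger}}

The orientation-preserving charts of a flat family on $\R^n$ over $P$, restricted to $P\times\{0\}$, define a $\Gamma^{1,\mathrm{vol}}_n$-structure on $P$. Their derivatives identify its normal bundle with $P\times\R^n$. Acting on the family by a map $P\to\SL_n(\R)$ leaves this structure unchanged and changes the identification by that map. We therefore obtain a map from the Borel construction $Y\hq\SL_n(\R)$ to $B\Gamma_n^{1,\mathrm{vol}}$, under which the normal bundle pulls back to the tautological bundle of $B\SL_n(\R)$. By Proposition \ref{prop:fixed}, the projection $Y\hq\SL_n(\R)\to B\SL_n(\R)$ has a section. \qed

\subsection{Proof of Theorem \ref{thm:main}}

Let $W=M\cup(\partial M\times[0,\infty))$. As $\partial M\neq\emptyset$, we may extend $\mu$ to $W$ in such a way that $W\setminus M$ contains a tail. Write $\mathcal{H}=\Diff_\partial(M)$, which acts on $W$.

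Composing $s$ with the projection to $E\GL_n$ gives a point $s_W\in\Sect(W)$ fixed by $\mathcal{H}$. The manifold $W\setminus M$ has the homotopy type of a complex of dimension $n-1$, and $Y$ is $(n-1)$-connected. So there is a path in $\Sect(W\setminus M)$ from the restriction of $s_W$ to $j(\mu)$. As $\mathcal{H}$ acts trivially on $\Sect(W\setminus M)$, this path and $s_W$ define a fixed point of $\Sect_c(W)$. It gives a section of the second map in
\[
\F_c(W)\hq\mathcal{H}\longrightarrow\Sect_c(W)\hq\mathcal{H}\longrightarrow B\mathcal{H}.
\]
By Theorem \ref{thm:scanning} and the Serre spectral sequence, the first map is an isomorphism on homology with any coefficients pulled back from $B\mathcal{H}$, and hence in any generalised homology theory. Thus every homology class $x$ of $B\mathcal{H}$, of either kind, lifts to $\F_c(W)_e\hq\mathcal{H}$. Here the subscript denotes the component of a single excess $e$, which corresponds to the component of the fixed point.

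The lift is carried by a finite complex. So it comes from $\F_c(U)_e\hq\mathcal{H}$, where $U$ is the interior of $M'=M\cup(\partial M\times[0,R])$ for some $R$. Choose a point $\nu$ of $\F_c(U)_e$, and let $\mathcal{H}'$ be the presheaf of continuous families of compactly supported $C^1$ diffeomorphisms of $U$. Lemma \ref{lem:compact} (ii) defines a map $\F_c(U)_e\to\mathcal{H}'/G(U,\nu)$, which is equivariant for the inclusion $\mathcal{H}\to\mathcal{H}'$. This gives a commutative square
\[
\xymatrix{
\F_c(U)_e\hq\mathcal{H}\ar[r]\ar[d] & (\mathcal{H}'/G(U,\nu))\hq\mathcal{H}'\ar[d]\\
B\mathcal{H}\ar[r] & B\mathcal{H}'
}
\]
whose upper right-hand corner is $BG(U,\nu)$. So the image of $x$ in the homology of $B\mathcal{H}'$ comes from $BG(U,\nu)$.

Finally, $\nu$ extends to a smooth volume on the compact manifold $M'$. By Moser's theorem there is a diffeomorphism $M'\to M$ which carries $\nu$ to a constant multiple of $\mu$, and whose restriction to $M$ is isotopic to the identity through embeddings. Conjugation by it identifies $\mathcal{H}'$ with $\Diff^1_\partial(M)$, and $G(U,\nu)$ with the subgroup of tame elements of $\Diff^1_\partial(M,\mu)^\delta$. The isotopy shows that the lower map of the square becomes homotopic to the standard equivalence. Hence $x$ is in the image of the homology of this subgroup. \qed

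\subsection{Proof of Corollary \ref{cor:surfaces}}

If $b\geq1$ then $B\Diff_\partial(\Sigma_{g,b})\simeq B\Mod_{g,b}$ by \cite{ES}, and the first claim is dual to Theorem \ref{thm:main}. For $b=0$, extend diffeomorphisms of $\Sigma_{g,1}\subset\Sigma_{g,0}$ by the identity, and use that $H_i(\Mod_{g,1})\to H_i(\Mod_{g,0})$ is surjective for $i\leq\frac23g$ \cite{Harer,RW}. The classes $\kappa_i$ are algebraically independent in the stable rational cohomology of the mapping class groups \cite{Miller,Morita}, and the degrees at most $\frac13(2g-2)$ are stable \cite{RW}. This gives the second claim. \qed

\end{document}
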